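\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Ult}{\mathfrak{U}}
\newcommand{\VN}{\mathfrak{N}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
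\numberwithin{equation}{section}

\begin{document}

\title[Quantum metric dimension and regularity]{Quantum Metric Dimension and the Regularity of Simple C*-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L89, 46L35, 46L05.}
\keywords{Quantum metric spaces, metric dimension, polynomial growth, rapid decay, Jiang-Su algebra, stable rank, strict comparison}

\begin{abstract}
We prove that a simple, infinite dimensional C*-algebra which carries a quantum metric of finite dimension has stable rank one, and absorbs the Jiang-Su algebra if it is nuclear. A tracial Sobolev inequality has the same consequences. It follows that every separable, simple, unital, infinite dimensional C*-algebra of polynomial growth is $\JS$-stable, and that the reduced C*-algebra of every countable C*-simple group with rapid decay has stable rank one and strict comparison.
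\end{abstract}

\maketitle

\section{Introduction}

A quantum compact metric space \cite{Connes89,Rieffel98,Latremoliere16} is a unital C*-algebra endowed with an analogue of the Lipschitz seminorm. Latr\'emoli\`ere and Packer \cite{LP} constructed such seminorms on noncommutative solenoids from their description as inductive limits of quantum tori, and expressed the hope that metric geometry would become a tool for C*-algebra theory itself. This calls for results in the opposite direction: what does a quantum metric say about the C*-algebra which carries it? For compact metric spaces, a classical answer is that the box dimension bounds the covering dimension. The noncommutative counterpart of the covering dimension is the nuclear dimension. For a separable, simple, unital, nuclear, infinite dimensional C*-algebra $\A$, it is finite exactly when $\A\cong\A\otimes\JS$, where $\JS$ is the Jiang-Su algebra, and it is then at most one \cite{Winter12,CETWW}. This property, called $\JS$-stability, is the main hypothesis of the classification theorem. It can fail, even for inductive limits of homogeneous algebras with a unique trace \cite{Villadsen}.

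Our main result shows that, for simple nuclear algebras, finite metric dimension forces $\JS$-stability. We assume no group action, no inductive limit structure, and nothing about the simplex of traces. In the presence of the universal coefficient theorem, an inductive limit structure is then a consequence of the metric. Without nuclearity, we still obtain stable rank one, as well as strict comparison when the trace is unique.

Metric dimension for C*-algebras was introduced by Kerr \cite{Kerr}. Earlier, Kirchberg and Vaillant \cite{KV} proved that subexponential growth implies nuclearity. The finer consequences of growth known to us concern groups and their actions: see \cite{EGM} for virtually nilpotent groups, and \cite{DZ,Naryshkin} for dynamical comparison. Rapid decay has been used to prove stable rank one \cite{DHR} and strict comparison \cite{AGKP}, in combination with a form of freeness; Ozawa \cite{Ozawa} obtained such results from boundary actions. Our argument uses no freeness, and it treats polynomial growth and rapid decay together.

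\begin{notation}
For a unital C*-algebra $\A$, the set of tracial states is $T(\A)$. For $\tau\in T(\A)$, we set $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$ for a positive matrix $a$ over $\A$, with $\tau$ extended without normalization. Cuntz subequivalence is denoted by $\precsim$, and $\her(a)$ is the hereditary subalgebra generated by $a$. We often use that $c\leq b+t$, with $c=c^*$, $b\geq0$ and $t>0$, implies $(c-t)_+\precsim b$. All random elements take finitely many values, and $\E$ is the expectation.
\end{notation}

\begin{definition}\label{lip-def}
A \emph{Lipschitz algebra} $(\A,\Lip)$ of constant $\kappa\geq1$ is a unital C*-algebra $\A$ with a lower semicontinuous seminorm $\Lip:\A\to[0,\infty]$, finite on a dense subspace $\dom(\Lip)$, such that $\Lip(1)=0$, $\Lip(x^*)=\Lip(x)$, and:
\begin{equation*}
\Lip(xy)\leq\kappa\left(\|x\|\Lip(y)+\Lip(x)\|y\|\right)\qquad(x,y\in\dom(\Lip)).
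\end{equation*}
For $R\geq1$, we write $|x|_R=\|x\|+\Lip(x)/R$.
\end{definition}

Every Leibniz quantum compact metric space, as defined in \cite{Latremoliere16,LP}, is a separable Lipschitz algebra of constant $4$, once its Lip-norm is extended from the self-adjoint elements by $\Lip(x)=\sup_{|z|=1}\Lip(\operatorname{Re}(zx))$.

\begin{definition}\label{dim-def}
Let $(\A,\Lip)$ be a Lipschitz algebra. For $\delta\in(0,1)$, let $N(\delta)$ be the infimum of $\|T\|\rank(T)$ over the bounded linear maps $T:\A\to\A$ such that $\|x-Tx\|\leq\delta|x|_1$ for all $x\in\dom(\Lip)$. The \emph{metric dimension} of $(\A,\Lip)$ is:
\begin{equation*}
\limsup_{\delta\to0}\frac{\log N(\delta)}{\log(1/\delta)}.
\end{equation*}
We say that $(\A,\Lip)$ satisfies a \emph{tracial Sobolev inequality} when there are $\tau\in T(\A)$ and $C,d>0$ such that $\|x\|\leq\delta|x|_1+C\delta^{-d}\|x\|_{2,\tau}$ for all $x\in\dom(\Lip)$ and $\delta\in(0,1)$.
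\end{definition}

Our dimension is a variant of Kerr's, with linear maps in place of subspaces. It dominates Kerr's dimension, and both give the upper box dimension of a classical compact metric space.

\begin{theorem}\label{main-thm}
Let $(\A,\Lip)$ be a Lipschitz algebra, with $\A$ separable, simple and infinite dimensional. Assume that $(\A,\Lip)$ has finite metric dimension, or that it satisfies a tracial Sobolev inequality. Then:
\begin{enumerate}
\item $\A$ has a tracial state and has stable rank one;
\item if $\A$ is nuclear, then $\A\cong\A\otimes\JS$;
\item if $T(\A)=\{\tau\}$, then $\A$ has strict comparison: $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$, for all positive matrices $a,b$ over $\A$.
\end{enumerate}
\end{theorem}

The core of the proof is Theorem (\ref{comparison-thm}), which constructs Cuntz subequivalences by successive corrections. Given a large integer $K$, each correction multiplies the Lipschitz seminorm by a fixed power of $K$, while it reduces a Hilbert-Schmidt measure of the error by a factor exponential in $K$. The metric hypothesis then turns this estimate into a norm estimate. The strategy is inspired by resampling \cite{MT} on graphs of slow growth \cite{CGMPT}, by augmenting paths \cite{LN,DZ}, and by the entropy method for random walks \cite{KaiV}.

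Section 4 deduces Theorem (\ref{main-thm}) from Theorem (\ref{comparison-thm}) and does not use the metric. In particular, it proves that strict comparison implies $\JS$-stability, as predicted by the Toms-Winter conjecture, in the unital stably finite case. The published versions of this implication known to us require a further hypothesis \cite{MS,KR,Winter12,CETW}, so we give a full proof. This subject is moving quickly, and we claim no priority for that section.

\section{Small operators from finite metric dimension}

The two assumptions of Theorem (\ref{main-thm}) have a common consequence, which is all that we shall use.

\begin{hypothesis}\label{main-hyp}
Let $(\A,\Lip)$ be a Lipschitz algebra of constant $\kappa$, with $\A$ simple. Assume that $\A$ is a unital subalgebra of a von Neumann algebra $\VN$ with a faithful normal semifinite trace $\Tr$, whose $L^p$-norms are denoted by $\|\cdot\|_p$. Assume that there are a projection $\Omega\in\VN$ with $\Tr\Omega=1$ and numbers $C,d\geq1$ such that, for each $\delta\in(0,1)$, there is a projection $Q\in\VN$ satisfying, for all $x\in\dom(\Lip)$:
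\begin{gather}
\|x\|\leq\delta|x|_1+C\delta^{-d}\|x\Omega\|_2,\label{sobolev-eq}\\
\|Q\|_2\leq C\delta^{-d}\quad\text{and}\quad\|(1-Q)x\Omega\|_2\leq\delta|x|_1.\label{width-eq}
\end{gather}
\end{hypothesis}

\begin{proposition}\label{hyp-prop}
Under the assumptions of Theorem (\ref{main-thm}), Hypothesis (\ref{main-hyp}) holds.
\end{proposition}

\begin{proof}
Given a tracial Sobolev inequality, take $\VN=\pi_\tau(\A)''$, $\Tr=\tau$ and $\Omega=Q=1$.

If the metric dimension is finite, choose maps $T_k$ as in Definition (\ref{dim-def}) for $\delta=2^{-k}$, $k\geq1$, with $\|T_k\|\rank(T_k)\leq C2^{kd}$. An Auerbach basis of $T_k(\A)$ provides $\rank(T_k)$ functionals $f_i$ on $\A$, of norm at most $\|T_k\|$, with $\|T_kx\|\leq\sum_i|f_i(x)|$. By polar decomposition, $|f_i(x)|\leq\|f_i\|\psi_i(x^*x)^{1/2}$ for some states $\psi_i$. Let $\varphi_k$ be their average and $\varphi=\sum_k2^{-k}\varphi_k$. Then:
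\begin{equation*}
\|x\|\leq2^{-k}|x|_1+C2^{k(d+1)}\varphi(x^*x)^{1/2}.
\end{equation*}
Let $\VN$ be the algebra of all bounded operators on the GNS space of $\varphi$, with cyclic vector $\xi$. Let $\Omega$ and $Q$ be the projections onto $\C\xi$ and $T_k(\A)\xi$. As $\|T_k\|\geq\frac12$, both conditions hold after increasing $C$ and $d$.
\end{proof}

We shall form long products, and we need their seminorms to grow polynomially in the number of factors.

\begin{lemma}\label{calculus-lemma}
Let $(\A,\Lip)$ be a Lipschitz algebra of constant $\kappa$, and define $\nu$ by $(3\kappa^2)^\nu=2$. For all contractions $x_1,\ldots,x_m\in\dom(\Lip)$:
\begin{equation}\label{chain-eq}
\Lip(x_1\cdots x_m)^\nu\leq2\sum_{i}\Lip(x_i)^\nu.
\end{equation}
Moreover, there are $c$ and $r$, depending only on $\kappa$, such that $\Lip(f(x))\leq c\|f\|_{C^r}\Lip(x)$ for every self-adjoint contraction $x\in\dom(\Lip)$ and every smooth $f$ on $[-1,1]$.
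\end{lemma}

\begin{proof}
For three contractions, $\Lip(xyz)^\nu\leq2\max\{\Lip(x),\Lip(y),\Lip(z)\}^\nu$. Choose $k$ such that the indices $i<k$ and the indices $i>k$ each carry at most half of $\sum_i\Lip(x_i)^\nu$. Splitting the product at $x_k$ proves (\ref{chain-eq}) by induction. The exponential series then bounds $\Lip(e^{isx})$ for $|s|\leq1$, and (\ref{chain-eq}) gives $\Lip(e^{isx})\leq c'(1+|s|)^{1/\nu}\Lip(x)$ for all real $s$. We conclude by Fourier inversion and lower semicontinuity.
\end{proof}

Traces on $\A$ need not detect the errors in our construction, so we measure them in $\VN$.

\begin{definition}\label{small-def}
Assume Hypothesis (\ref{main-hyp}) and fix $R\geq1$. Let $\Pc$ be the convex hull of $\{x\Omega x^*:|x|_R\leq1\}$, and set $\|y\|_\Pc=\sup_{\rho\in\Pc}\Tr(y\rho y^*)^{1/2}$ for $y\in\VN$. We call $y$ \emph{$(\alpha,\beta)$-small} when $y=y_1+y_2$ in $\VN$, with $\|y_1\|_2<\alpha$ and $\|y_2\|_\Pc\leq\beta$.
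\end{definition}

The parameters add under sums, and are unchanged under left multiplication by a contraction. Since $|vx|_R\leq\kappa|v|_R|x|_R$, we have $v\Pc v^*\subseteq\kappa^2|v|_R^2\Pc$. Thus right multiplication by a nonzero $v\in\dom(\Lip)$ multiplies both parameters by at most $\kappa|v|_R$. Last, if $y$ is $(\alpha,\beta)$-small and $0\leq\omega\leq\lambda\rho$ with $\rho\in\Pc$, then:
\begin{equation}\label{test-eq}
\|y\omega^{1/2}\|_2\leq\|\omega\|^{1/2}\alpha+\lambda^{1/2}\beta.
\end{equation}
The next lemma provides decompositions to which (\ref{test-eq}) can be applied.

\begin{lemma}\label{split-lemma}
If $v$ is $(\alpha,\beta)$-small and $\lambda>0$, then there are $\rho\in\Pc$ and a positive contraction $q\in\VN$ such that:
\begin{equation*}
q\leq\lambda\rho,\qquad\|vq\|_2<\alpha,\qquad\|v(1-q)\|_\Pc^2\leq\beta^2+\alpha^2/\lambda.
\end{equation*}
\end{lemma}

\begin{proof}
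On the convex set of pairs $(\mu,Z)$ with $0\leq\mu\leq\lambda$ and $Z\in\mu\Pc$, let:
\begin{equation*}
F(\mu,Z)=\Tr\left(vZ(1+Z)^{-1}v^*\right)-\mu\beta^2.
\end{equation*}
If $v=v_1+v_2$ as in Definition (\ref{small-def}), then:
\begin{equation*}
v_1v_1^*+v_2Zv_2^*-vZ(1+Z)^{-1}v^*=(v_1-v_2Z)(1+Z)^{-1}(v_1-v_2Z)^*\geq0.
\end{equation*}
Hence $\sup F\leq\|v_1\|_2^2<\alpha^2$. For $s\in(0,1)$, choose $(\mu_0,Z_0)$ at which $F$ is within $s^2$ of its supremum. Set $q=Z_0(1+Z_0)^{-1}\leq Z_0$ and $w=v(1-q)$, so that:
\begin{equation*}
F(\mu_0,Z_0)=\|vq\|_2^2+\Tr(wZ_0w^*)-\mu_0\beta^2.
\end{equation*}
By the resolvent identity, moving a fraction $s$ of the way to any $(\mu,Z)$ changes $F$ by $s\left(\Tr(w(Z-Z_0)w^*)-(\mu-\mu_0)\beta^2\right)+O(s^2)$. The error is uniform, as $\Pc$ is bounded in norm and in trace. Therefore, for small enough $s$ and all $(\mu,Z)$:
\begin{equation*}
\|vq\|_2^2+\Tr(wZw^*)-\mu\beta^2\leq\sup F+O(s)<\alpha^2.
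\end{equation*}
The cases $\mu=0$ and $\mu=\lambda$ give our two estimates.
\end{proof}

We now show that a density which detects a commutator can be spread out by a definite amount. For $r\in[0,1]$, let $\zeta_r(s)=(\sqrt{s}-r)_+$. For $r>0$, let $F_r$ be the $C^1$ function which vanishes on $[0,r^2]$ and satisfies $F_r''(s)=1/s$ for $s>r^2$, and set $S_r(\omega)=\Tr F_r(\omega)$.

\begin{lemma}\label{entropy-lemma}
Let $\omega\in\VN$ be a positive contraction with $m=\Tr\omega\in(0,\infty)$, and let $0<r\leq r'\leq1$. Then $0\leq S_r(\omega)\leq2m\log(1/r)$, and replacing $\omega$ with $\frac12(\omega+u^*\omega u)$ does not increase $S_r$, for any unitary $u$. If $W$ is a contraction, $\varepsilon\in(0,1)$, and:
\begin{equation*}
\Tr\left(\left(\zeta_r(\omega)^2-\zeta_{r'}(\omega)^2\right)(W^*W-WW^*)\right)\geq\varepsilon m,
\end{equation*}
then this replacement with $u=\exp(i\varepsilon\operatorname{Re}(W)/8)$ decreases $S_r$ by at least $2^{-16}\varepsilon^4m$.
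\end{lemma}

\begin{proof}
The first bound holds since $0\leq F_r'\leq2\log(1/r)$ on $[0,1]$. With $s_0=\max\{s,r^2\}$ and $t_0=\max\{t,r^2\}$, Taylor's formula gives:
\begin{equation*}
F_r(s)-F_r(t)-F_r'(t)(s-t)\geq s_0\log\frac{s_0}{t_0}-s_0+t_0\geq(\sqrt{s_0}-\sqrt{t_0})^2\geq(\zeta(s)-\zeta(t))^2
\end{equation*}
for $\zeta\in\{\zeta_r,\zeta_{r'}\}$. Let $\omega'=u^*\omega u$ and $\bar\omega=\frac12(\omega+\omega')$. Integrate this inequality against the positive measure $I\times J\mapsto\Tr(1_I(\omega)1_J(\bar\omega))$, which is finite away from the origin. Do the same with $\omega'$ in place of $\omega$, and average. The linear terms cancel, and:
\begin{equation}\label{gap-eq}
S_r(\omega)-S_r(\bar\omega)\geq\tfrac14\|\zeta(\omega)-\zeta(\omega')\|_2^2.
\end{equation}

Now write $W=p+ip'$ with $p,p'$ self-adjoint, so $W^*W-WW^*=2i[p,p']$. Let $\sigma=\zeta_r(\omega)^2-\zeta_{r'}(\omega)^2$, so $0\leq\sigma\leq\omega$. As $\|e^{isp}p'e^{-isp}-p'-is[p,p']\|\leq2s^2$, the choice $s=\varepsilon/8$ yields $\|u^*\sigma u-\sigma\|_1\geq\varepsilon^2m/32$. Since $\|\zeta(\omega)^2-\zeta(\omega')^2\|_1\leq2\sqrt m\|\zeta(\omega)-\zeta(\omega')\|_2$, one of our two functions $\zeta$ satisfies $\|\zeta(\omega)-\zeta(\omega')\|_2\geq\varepsilon^2\sqrt m/128$. We conclude by (\ref{gap-eq}).
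\end{proof}

Inequalities between traces enter through the following lemma, whose first half is a form of the equivalence theory of Cuntz and Pedersen \cite{CP}. We allow $T(\A)$ to be empty here.

\begin{lemma}\label{random-lemma}
Assume Hypothesis (\ref{main-hyp}) and let $0<\eta\leq\frac1{100}$. Let $a,a',b\in\A$ be positive contractions with $a'a=a$, $b\neq0$, and $\tau(a')\leq\eta d_\tau(b)$ for all $\tau\in T(\A)$. Then there are a positive $\tilde b\precsim b$ and a random contraction $Y\in\dom(\Lip)\cap\overline{\tilde b\A}$ such that:
\begin{equation*}
\E(YY^*)\leq4\eta\quad\text{and}\quad a\,\E(Y^*Y)\,a\geq\tfrac18a^2.
\end{equation*}
\end{lemma}

\begin{proof}
Traces on $\A$ are faithful, so by compactness, some $b'=b^{1/n}$ satisfies $\tau(a')<2\eta\tau(b')$ for all $\tau$. By the Hahn-Banach theorem, $2\eta b'-a'$ is interior to the cone generated by the positive elements and the elements $ww^*-w^*w$. Hence there are $\delta>0$ and finitely many $w_k$ with:
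\begin{equation*}
D:=2\eta b'+\sum_kw_k^*w_k\geq a'+\delta+\sum_kw_kw_k^*.
\end{equation*}
Let $y=(2\eta b')^{1/2}D^{-1/2}$, $y_k=w_kD^{-1/2}$, and $\Theta(x)=\sum_ky_kxy_k^*$. Then $y^*y+\sum_ky_k^*y_k=1$ and $\Theta(D)\leq D-a'-\delta$. Thus $\sum_{j<J}\Theta^j(a')\leq D$ for all $J$, and $\|\Theta^J(a')\|\to0$. By simplicity, there are finitely many $t_l\in\overline{b\A}$ with $\sum_lt_l^*t_l=1$. Let $(z_i)$ list the elements:
\begin{equation*}
y\,y_{k_j}\cdots y_{k_1}(a')^{1/2}\quad(0\leq j<J)\qquad\text{and}\qquad t_l\,y_{k_J}\cdots y_{k_1}(a')^{1/2}.
\end{equation*}
They lie in $\overline{b\A}$ and $\sum_iz_i^*z_i=a'$. For large $J$, we also have $\sum_iz_iz_i^*\leq3\eta$.

Let $G=\sum_i\epsilon_iz_i$, where the $\epsilon_i$ are independent and uniform on the fourth roots of unity. Then $\E(G^*G)=a'$ and $\E\left((G^*G-a')^2\right)=\sum_{i\neq j}z_i^*z_jz_j^*z_i\leq3\eta$. The contraction $Y_0=G(1+G^*G)^{-1/2}$ satisfies $\E(Y_0Y_0^*)\leq3\eta$. Since $s/(1+s)\geq\frac14-(s-1)^2$ for $s\geq0$, it also satisfies $\E(Y_0^*Y_0)\geq\frac14-3\eta-(1-a')^2$. So every random contraction close enough to $Y_0$ satisfies our two inequalities.

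Finally, choose a smooth function $f$ with values in $[0,1]$, vanishing on a neighborhood of $(-\infty,0]$, such that $f(b)Y_0$ is close to $Y_0$. If $b''\in\dom(\Lip)$ is self-adjoint and close enough to $b$, then $\tilde b=f(b'')\precsim b$, and $\tilde b$ is close to $f(b)$. Take for $Y$ the product of $\tilde b$ with a contraction in $\dom(\Lip)$ close to $Y_0$.
\end{proof}

\begin{corollary}\label{trace-cor}
Under Hypothesis (\ref{main-hyp}), the algebra $\A$ has a tracial state.
\end{corollary}

\begin{proof}
Otherwise, apply Lemma (\ref{random-lemma}) with $a=a'=b=1$ and $4\eta=9^{-d-1}$. Let $W$ be a product of $n$ independent copies of $Y$ and $\omega=\E(W\Omega W^*)$. Then $\Tr\omega\geq8^{-n}$ and $\|\omega\|\leq(4\eta)^n$. With $\delta=3^{-n}$ in (\ref{width-eq}), we get $8^{-n/2}\leq\|\omega^{1/2}\|_2\leq3^{-n}(C+\max|W|_1)$. This fails for large $n$, since $\max|W|_1$ grows polynomially by (\ref{chain-eq}).
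\end{proof}

\section{Comparison of positive elements by successive corrections}

We now have the tools to prove our central estimate.

\begin{theorem}\label{comparison-thm}
Assume Hypothesis (\ref{main-hyp}). There are $K\in\N$ and $\eta>0$, depending only on $\kappa$ and $d$, with the following property. If $a,b_1,\ldots,b_K\in\A$ are positive, the $b_i$ are nonzero, and $d_\tau(a)\leq\eta d_\tau(b_i)$ for all $i$ and all $\tau\in T(\A)$, then $a\precsim b_1\oplus\cdots\oplus b_K$.
\end{theorem}

\begin{proof}
A number is called \emph{moderate} when it is at most $K^c$, with $c$ depending only on $\kappa$. We set:
\begin{equation*}
\gamma=\sqrt{15/16},\qquad\theta=\frac{1}{64K^2},\qquad\eta=\frac{\theta^2}{1024},\qquad\Gamma=K^{c_0}.
\end{equation*}
The exponents of the moderate bounds below will not depend on $c_0$. We first choose $c_0$ larger than all of them, and then $K\geq2$ so large that:
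\begin{equation}\label{constants-eq}
\Gamma^\nu\geq64,\qquad\log\Gamma\leq K,\qquad\gamma^K\Gamma^{(d+2)^2}\leq1.
\end{equation}

\emph{Step 1: the induction.} Let $\varepsilon>0$. Applying smooth functions to a self-adjoint element of $\dom(\Lip)$ close to $a$, we obtain positive contractions $a_0,a_1,a_2,a_3\in\dom(\Lip)$ with $a_{k+1}a_k=a_k$, $(a-\varepsilon)_+\precsim a_0$ and $a_3\precsim a$. It suffices to prove that $a_0\precsim\bigoplus_ib_i$. By Lemma (\ref{random-lemma}), after replacing each $b_i$ with a Cuntz smaller element, there are random contractions $Y_i\in\dom(\Lip)\cap\overline{b_i\A}$ with:
\begin{equation}\label{Y-eq}
\E(Y_iY_i^*)\leq4\eta\quad\text{and}\quad a_2\E(Y_i^*Y_i)a_2\geq\tfrac18a_2^2.
\end{equation}
Let $e=1-a_1$. Let $R_0\geq1$ bound $\Lip$ on $e$, $a_2$ and all the values of the $Y_i$.

Fix $N\geq1$, to be chosen at the end. Put $R_n=\Gamma^nR_0$, and use Definition (\ref{small-def}) with $R=R_N$. By (\ref{width-eq}) with $\delta=\Gamma^{-(d+3)N}$, the unit, and hence every contraction, is $(\alpha_0,\beta_0)$-small, where:
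\begin{equation*}
\alpha_0=2C\Gamma^{d(d+3)N}\quad\text{and}\quad\beta_0=R_0\Gamma^{-(d+2)N}.
\end{equation*}
Let $\alpha_n=(\Gamma\gamma^K)^n\alpha_0$ and $\beta_n=\Gamma^n\beta_0$. For $0\leq n\leq N$, we construct columns $X_n=(x_n^1;\ldots;x_n^K;eg_n)$ of norm at most $1$, with \emph{defects} $h_n=1-X_n^*X_n$, such that:
\begin{enumerate}
\item[(a)] $x_n^i\in\overline{b_i\A}$, $x_n^ia_2=x_n^i$, $h_na_2=h_n$, and $g_n$ is invertible;
\item[(b)] $\Lip$ is at most $R_n$ on the entries of $X_n$;
\item[(c)] $h_n$ is $(\alpha_n,\beta_n)$-small;
\item[(d)] $(x_{l+1}^i-x_l^i)^*$ is $(\Gamma_1\alpha_l,\Gamma_1\beta_l)$-small for $l<n$, where $\Gamma_1$ is a moderate number given by Step 4.
\end{enumerate}
We start with $x_0^i=0$ and $g_0=1$. Assume that $X_0,\ldots,X_n$ are constructed, with $n<N$. We call an element \emph{tame} when its norm is moderate and its seminorm $\Lip$ is at most a moderate multiple of $R_n$. By the choice of $\Gamma$, each tame element $v$ below satisfies $\Lip(v)\leq R_{n+1}\leq R$, so $|v|_R\leq\|v\|+1$.

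\emph{Step 2: placing the defect.} We shall find tame contractions $Z_i\in\overline{b_i\A}$ such that, with $v_0=h_n$ and $v_i=a_2(1-Z_i^*Z_i)v_{i-1}$, we have for $1\leq i\leq K$:
\begin{equation}\label{Z-eq}
\|(x_n^i)^*Z_i\|\leq\theta\quad\text{and}\quad v_i\text{ is }\left(\gamma^i\alpha_n,\sqrt{i+1}\,\beta_n\right)\text{-small.}
\end{equation}
Our bound on $\Lip(Z_i)$ will not involve $Z_1,\ldots,Z_{i-1}$. Thus all the $v_i$ are tame by (\ref{chain-eq}).

Fix $i$, and write $v=v_{i-1}$, $Y=Y_i$, $x_j=x_j^i$ and $\alpha=\gamma^{i-1}\alpha_n$. Lemma (\ref{split-lemma}), with $\lambda=\alpha^2/\beta_n^2$, gives $q$ with $\|vq\|_2<\alpha$ and $\|v(1-q)\|_\Pc\leq\sqrt{i+1}\,\beta_n$. If $\|vq\|_2<\gamma\alpha$, take $Z_i=0$. Otherwise, consider densities:
\begin{equation}\label{omega-eq}
\omega=\E\left(UYvq^2v^*Y^*U^*\right),
\end{equation}
where $U$ is a random unitary in $1+\her(b_i)$, independent of $Y$. They are positive contractions with the same trace $m$. As $v\in a_2\A$, Expression (\ref{Y-eq}) gives $m\geq\|vq\|_2^2/8\geq\alpha^2/9$. In Step 3, we find a tame $U$ such that:
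\begin{equation}\label{free-eq}
\Tr(\omega x_nx_n^*)\leq\theta^2m/4.
\end{equation}

Granting this, let $f:[0,\infty)\to[0,1]$ be a rescaling of a fixed smooth function, equal to $1$ on $[0,\theta^2/2]$ and to $0$ on $[\theta^2,\infty)$. The random contraction $Z=f(x_nx_n^*)UY$ is tame, lies in $\overline{b_i\A}$, and satisfies $\|x_n^*Z\|\leq\theta$. Since $1-f(s)^2\leq2s/\theta^2$, we have $\E\|Zvq\|_2^2\geq m/2\geq\|vq\|_2^2/16$. So some value $Z_i$ of $Z$ satisfies:
\begin{equation*}
\|(1-Z_i^*Z_i)vq\|_2^2\leq\|vq\|_2^2-\|Z_ivq\|_2^2<\gamma^2\alpha^2.
\end{equation*}
The decomposition $v_i=v_iq+v_i(1-q)$ then proves (\ref{Z-eq}).

\emph{Step 3: avoiding the range of $x_n$.} We keep the notation of Step 2. We shall average $\omega$ using unitaries built from $x_1,\ldots,x_n$. The point is that $x_n$, whose seminorm is the largest, is needed only a moderate number of times. Set $r_0=0$, $r_{n+1}=1$, and for $1\leq j\leq n$:
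\begin{equation*}
r_j=(\gamma^K/\Gamma)^{2(n-j+2)}\quad\text{and}\quad\varepsilon_j=2^{-(n-j+1)}\cdot4\eta.
\end{equation*}
A \emph{move of type $j$} replaces $\omega$ with $\frac12(\omega+u^*\omega u)$, where $u=\exp(i\varepsilon_j\operatorname{Re}(yx_j^*)/8)$ for some value $y$ of $Y$ (in this exponential, $i^2=-1$). The move is allowed only if it decreases $S_{r_j}(\omega)$ by at least $2^{-16}\varepsilon_j^4m$. Moves preserve the form (\ref{omega-eq}).

Start from $U=1$ and make moves for as long as possible. By Lemma (\ref{entropy-lemma}) and (\ref{constants-eq}), no move increases any $S_{r_j}$, and $0\leq S_{r_j}\leq8K(n-j+2)m$. So the process stops, and the number of moves of type $j$ is at most a moderate multiple of $32^{n-j}$. Such a move has $\Lip(u)\leq cR_j$, with $c$ depending only on $\kappa$. Since:
\begin{equation*}
\sum_{j=1}^n32^{n-j}R_j^\nu=R_n^\nu\sum_{j=1}^n(32\,\Gamma^{-\nu})^{n-j}\leq2R_n^\nu,
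\end{equation*}
the final $U$ is tame by (\ref{chain-eq}). In particular $|UYv|_R\leq2$, so $\omega\leq4\kappa^2\lambda\rho$ for some $\rho\in\Pc$.

Suppose that the final $\omega$ violates (\ref{free-eq}). Write $\omega=\sum_{j=0}^n\omega_j$, where $\omega_j=\zeta_{r_j}(\omega)^2-\zeta_{r_{j+1}}(\omega)^2\geq0$. For $l<n$, the operator $\sigma_l=\sum_{j\leq l}\omega_j$ satisfies $\sigma_l\leq\omega$ and $\|\sigma_l\|\leq2r_{l+1}$. Moreover $\alpha_l\leq\gamma^{-K(n-l+1)}\alpha$. By Minkowski's inequality, (d) and (\ref{test-eq}):
\begin{align*}
\Big(\sum_{j=0}^n\|(x_n-x_j)^*\omega_j^{1/2}\|_2^2\Big)^{1/2}
&\leq\sum_{l<n}\|(x_{l+1}-x_l)^*\sigma_l^{1/2}\|_2\\
&\leq\Gamma_1\sum_{l<n}\left(\sqrt{2r_{l+1}}\,\alpha_l+2\kappa\alpha\beta_l/\beta_n\right)\\
&\leq4\kappa\Gamma_1\alpha\sum_{l<n}\Gamma^{l-n}\leq\frac{8\kappa\Gamma_1\alpha}{\Gamma}\leq\frac{\theta\sqrt m}{4}.
\end{align*}
The last inequality holds because $\Gamma$ exceeds the moderate number $96\kappa\Gamma_1/\theta$. As $x_0=0$, we deduce that $\sum_{j=1}^n\Tr(\omega_jx_jx_j^*)\geq\theta^2m/16$.

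Let $W_j=Yx_j^*$. By (a) and (\ref{Y-eq}), we have $\E(W_j^*W_j)\geq x_jx_j^*/8$ and $\E(W_jW_j^*)\leq4\eta$. Hence:
\begin{equation*}
\sum_{j=1}^n\E\Tr\left(\omega_j(W_j^*W_j-W_jW_j^*)\right)\geq\frac{\theta^2m}{128}-4\eta m=4\eta m>\sum_{j=1}^n\varepsilon_jm.
\end{equation*}
By Lemma (\ref{entropy-lemma}), another move is allowed. This contradiction proves (\ref{free-eq}).

\emph{Step 4: the correction.} Write $h=h_n$, and let:
\begin{equation*}
X'=X_n+(Z_1h;\ldots;Z_Kh;0),\qquad G=(X')^*X',\qquad\mu=\frac1{32K}.
\end{equation*}
We claim that:
\begin{equation}\label{lower-eq}
G+v_K^*v_K\geq\mu.
\end{equation}
Let $\xi$ be a unit vector in a faithful representation. We may assume that $\|v_K\xi\|\leq\frac14$. By (\ref{Z-eq}), as $2K\theta=\mu$:
\begin{equation*}
\|X'\xi\|^2\geq\|X_n\xi\|^2+\sum_i\|Z_ih\xi\|^2-\mu.
\end{equation*}
If $\|h\xi\|\leq\frac12$, then $\|X_n\xi\|^2\geq\frac12\geq2\mu$. Otherwise, the identity $h-v_i=a_2Z_i^*Z_ih+a_2(1-Z_i^*Z_i)(h-v_{i-1})$ gives $\sum_i\|Z_ih\xi\|\geq\|(h-v_K)\xi\|\geq\frac14$, whence $\sum_i\|Z_ih\xi\|^2\geq2\mu$. This proves (\ref{lower-eq}).

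Let $\phi>0$ be a rescaling of a fixed smooth function, with $s\phi(s)^2\leq1$ for $s\geq0$, and with equality for $s\geq\mu/4$. We define $X_{n+1}=X'\phi(G)$. Its entries are tame by Lemma (\ref{calculus-lemma}), so (b) holds. We have:
\begin{equation}\label{G-eq}
G-1=-h+\sum_i\left((x_n^i)^*Z_ih+hZ_i^*x_n^i+hZ_i^*Z_ih\right).
\end{equation}
Thus $(G-1)(1-a_2)=0$. As $\phi(1)=1$ and $\phi(G)$ is invertible, (a) holds. Next, write $\phi(s)-1=(s-1)\phi_1(s)$, so that:
\begin{equation*}
(x_{n+1}^i-x_n^i)^*=hZ_i^*+(G-1)\phi_1(G)(x_n^i+Z_ih)^*.
\end{equation*}
By (\ref{G-eq}), this is a sum of moderately many terms $whw'$ with $w,w'$ tame. So (d) follows from the smallness of $h$. The resulting moderate number $\Gamma_1$ depends only on $\kappa$ and on the number and the norms of these factors; in particular, it does not depend on $n$.

It remains to prove (c). The defect $h_{n+1}$ is a function of $G$ supported in $[0,\mu/4]$. Let $p=\chi(G)$, where $\chi$ is a rescaled smooth function with values in $[0,1]$, equal to $1$ on $[0,\mu/4]$ and to $0$ on $[\mu/2,\infty)$. By (\ref{lower-eq}), the element $J=pv_K^*v_Kp+1-p^2$ is at least $\mu/2$. Since $h_{n+1}p=h_{n+1}$:
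\begin{equation*}
h_{n+1}=(h_{n+1}v_K^*)\,v_K\,(pJ^{-1}).
\end{equation*}
The left factor is a contraction, and the right factor is tame. So (c) follows from (\ref{Z-eq}) and the choice of $\Gamma$.

\emph{Step 5: conclusion.} By (c) and (\ref{constants-eq}):
\begin{equation*}
\|h_N\Omega\|_2\leq\alpha_N+\beta_N\leq(2C+R_0)\Gamma^{-(d+1)N},
\end{equation*}
while $|h_N|_1\leq2\Gamma^{N+1}R_0$ by (b). We apply (\ref{sobolev-eq}) with $\delta=(4\Gamma^{N+1}R_0)^{-1}$ and obtain $\|h_N\|\leq\frac12+C'\Gamma^{-N}$, with $C'$ independent of $N$. For large $N$, the column $X_N$ is thus left invertible, and so is $X_Ng_N^{-1}$. With $y_i=x_N^ig_N^{-1}\in\overline{b_i\A}$, this means that $\sum_iy_i^*y_i+e^2\geq t$ for some $t>0$. As $ea_0=0$, we get $ta_0^2\leq\sum_ia_0y_i^*y_ia_0$. Hence $a_0\precsim\bigoplus_ib_i$.
\end{proof}

\section{Regularity from comparison}

The metric plays no further role in the proof of Theorem (\ref{main-thm}). Throughout this section, we assume:

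\begin{hypothesis}\label{comp-hyp}
The C*-algebra $\A$ is separable, simple, unital and infinite dimensional. It has a tracial state, and it satisfies the conclusion of Theorem (\ref{comparison-thm}) for some $K$ and $\eta$. We set $s_0=\lceil1/\eta\rceil+1$ and $s=Ks_0$.
\end{hypothesis}

We call $e$ \emph{thin} when $e=\varphi(e_{11})\neq0$ for an order zero map $\varphi:M_k\to\A$ with $k\geq s$; our order zero maps are completely positive contractions. Then $d_\tau(e)\leq1/k$ for all $\tau$. With $\B=\her(e)$, the algebra $M_s(\B)$ is identified with a hereditary subalgebra of $\A$. We write $\B^+=\B+\C1\subseteq\A$. By Glimm's lemma, such maps $\varphi$ exist for every $k$, with range in any given nonzero hereditary subalgebra.

\begin{lemma}\label{column-lemma}
Let $e$ be thin and $\B=\her(e)$. For $n>s$, the first columns of invertible matrices in $M_n(\B^+)$ are dense in $(\B^+)^n$.
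\end{lemma}

\begin{proof}
If the first $s$ entries of a column form a left invertible column, then row operations turn its last entry into $1$ and clear the others. So it suffices to approximate $x\in(\B^+)^s$ by left invertible columns. We may assume that the scalar part of $x$ is not zero.

Cut $x$ into $K$ columns $x_i$ of length $s_0$. For $\delta>0$, let $k:[0,\infty)\to[0,1]$ be continuous, null on $[0,\delta^2]$ and equal to $1$ on $[2\delta^2,\infty)$. Let $g(t)=(\delta^2-t)_+$, and set:
\begin{equation*}
x_i'=x_ik(x_i^*x_i),\qquad a=g\Big(\sum_i(x_i')^*x_i'\Big),\qquad b_i=g(x_ix_i^*)(e\otimes1_{s_0})g(x_ix_i^*).
\end{equation*}
Then $\|x_i-x_i'\|\leq2\delta$, $(x_i')^*b_i=0$ and $b_i\in M_{s_0}(\B)\subseteq\A$. For small $\delta$, we also have $a\in\B$.

Let $\tau\in T(\A)$ and let $p$ be the support of $e$ in $\pi_\tau(\A)''$, which commutes with $\B^+$. The complement in $p\otimes1_{s_0}$ of the range of $x_ip$ has trace at least $(s_0-1)\tau(p)$. On this complement, $g(x_ix_i^*)=\delta^2$, so $b_i$ is injective there. Thus $\eta d_\tau(b_i)\geq d_\tau(e)\geq d_\tau(a)$, and $a\precsim\bigoplus_ib_i$. Consequently, there is a column $y\in\B^s$, with blocks of the form $b_i^{1/2}r_i$, such that $\|y^*y-a\|<\delta^2/2$. Then $\|y\|\leq2\delta$, and $(x'+y)^*(x'+y)=(x')^*x'+y^*y\geq\delta^2/2$.
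\end{proof}

By simplicity, for every large $n$ there is a column $t$ of length $n$, with entries in $\overline{e\A}$, such that $t^*t=1$. The map $x\mapsto txt^*$ identifies $\A$ with a corner of $M_n(\B^+)$. This allows us to use Gaussian elimination, as in Rieffel's study of the stable rank \cite{Rieffel83}.

\begin{proposition}\label{sr-prop}
The algebra $\A$ has stable rank one.
\end{proposition}

\begin{proof}
As $\A$ is simple and finite, it suffices by \cite[Section 3]{Rordam} to approximate by invertibles any $x$ with $xe_0=e_0x=0$ for some positive $e_0\neq0$. Shrinking $e_0$, we find a positive contraction $c$ with $cx=xc=x$ and $ce_0=0$. Choose a thin $e$ with an identification $\iota:M_s(\B)\to\her(e_0)$ as above, and a column $t$ as above with $n>s$. Let $\varepsilon>0$, $y=x/\varepsilon$ and $X=1+tyt^*$.

By Lemma (\ref{column-lemma}) and elimination, $X$ is a limit of matrices $g(1_{n-s}\oplus X_0)g'$ with $g,g'$ invertible over $\B^+$. The scalar part of $X_0$ is then invertible, so we may assume that $X_0=1+w$ with $w\in M_s(\B)$. After a further perturbation, $fw=wf=w$ for a positive contraction $f\in M_s(\B)$. The matrix:
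\begin{equation*}
\begin{pmatrix}1+w&\delta f\\-\delta f&1-f\end{pmatrix}
\end{equation*}
has commuting entries and invertible determinant $1-f+\delta^2f^2$, for every $\delta>0$. So $(X\oplus(1-f))+\Delta$ is invertible for some such $f$ and some $\Delta$ of norm as small as we wish.

Let $r$ be the column of length $s$ over $\her(e_0)$ which implements $\iota$ on $f$, so $rr^*=f$ and $r^*r=\iota(f)$. The column $y_1=(ty;r)$ and the row $y_2=(ct^*,-r^*)$ satisfy $1+y_1y_2=X\oplus(1-f)$ and $y_2y_1=y-\iota(f)$. Since $1+\Delta+y_1y_2$ is invertible, so is $z=1+y_2(1+\Delta)^{-1}y_1\in\A$. The norms of $y_1,y_2$ are bounded independently of $f$. Thus $\|z-y\|\leq2$ for small $\Delta$, and $\|\varepsilon z-x\|\leq2\varepsilon$.
\end{proof}

Fix a free ultrafilter $\mathcal U$ on $\N$. Let $\Ult\supseteq\A$ be the quotient of $\ell^\infty(\A)$ by the ideal of sequences with $\lim_{\mathcal U}\sup_{\tau\in T(\A)}\|x_n\|_{2,\tau}=0$. A \emph{limit trace} on $\Ult$ is a trace of the form $\lim_{\mathcal U}\tau_n(x_n)$, with $\tau_n\in T(\A)$. Our next result is close to the work of Fu and Lin on tracial oscillation \cite{FL}, and to a recent preprint of Fu on algebras of stable rank one.

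\begin{lemma}\label{projection-lemma}
For every projection $q\in\Ult$ and every self-adjoint $c\in q\Ult q$, there is a projection $p\leq q$ which commutes with $c$ and satisfies $pc\geq0\geq(q-p)c$.
\end{lemma}

\begin{proof}
We first prove that, for every $\varepsilon>0$, any self-adjoint $c\in\A$ is a limit of self-adjoint elements $c'$ whose kernel in $\pi_\tau(\A)''$ has trace less than $\varepsilon$ for all $\tau\in T(\A)$. Choose a thin $e$ with $(s+1)d_\tau(e)<\varepsilon$ for all $\tau$. We let $\B^+$ act on the support of $e$ in each tracial GNS representation, and measure subspaces with the trace.

We claim that a dense set of self-adjoint $H\in M_n(\B^+)$ has the following property: after deleting the first row of $H$, the kernel has dimension at most $(s+1)d_\tau(e)$, for all $\tau$. This is trivial for $n\leq s+1$. For larger $n$, write $H$ without its first row as $(v,H_1)$, with $H_1$ self-adjoint of size $n-1$. By Lemma (\ref{column-lemma}), we may assume that $gv$ is the first basis vector $\xi_1$, for some invertible $g$. Then $g(v,H_1)(1\oplus g^*)=(\xi_1,gH_1g^*)$, whose kernel is isomorphic to that of $gH_1g^*$ without its first row. Our claim follows by induction, applied to $gH_1g^*$.

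Let $P=tt^*$, and choose such an $H$ close to $tct^*+1-P$. Let $D$ be the inverse of $(1-P)H(1-P)$ in its corner. The element $c'=t^*(H-HDH)t$ is close to $c$, and $(1-DH)t$ maps $\ker c'$ injectively into $\ker H$. This proves our first assertion. By compactness of $T(\A)$, the spectral projection of $c'$ for some neighborhood of $0$ still has trace less than $\varepsilon$ for all $\tau$.

Now let $c\in\Ult$ be self-adjoint. By the above, we may represent $c$ by self-adjoint elements $c_n$ whose spectral projection for $[0,\delta_n]$ has trace less than $1/n$ for all $\tau$, for some $\delta_n>0$. Let $f_n$ be continuous, nondecreasing, null on $(-\infty,0]$ and equal to $1$ on $[\delta_n,\infty)$. Then $p=(f_n(c_n))$ settles the case $q=1$. In general, apply this case to $c-(1+\|c\|)(1-q)$, of which $q$ is a spectral projection.
\end{proof}

We now construct central sequences by choosing almost disjoint tiles greedily. This is the scheme of Ornstein and Weiss \cite{OW}, used for dynamical systems in \cite{KS}. We also recall related preprints of Elliott and Niu and of Vaccaro, which assume additional local structure.

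\begin{lemma}\label{tiling-lemma}
Assume that $\A$ is nuclear, and let $t\in(0,1)$. There is $c\in(0,1)$ such that, for every separable C*-subalgebra $\Sigma\subseteq\Ult$ and every positive contraction $x\in\Ult$, some contraction $v\in\Ult\cap\Sigma'$ satisfies $v^2=0$ and, for all limit traces $\tau$:
\begin{equation}\label{tiling-eq}
\tau\left(x(v^*v+vv^*)\right)\geq c\,(\tau(x)-2t).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $x\in\A$, and to replace commutation with $\Sigma$ by $\|[u,v]\|_{2,\tau}^2\leq C_1\delta$ for $u$ in a given finite set $F$ of unitaries of $\A$, where $\delta>0$ is arbitrary and $C_1$ is universal. Indeed, a suitable coordinate of such a $v$ has the same properties on $T(\A)$ up to any prescribed error, and we may then argue one coordinate at a time. Let $\varepsilon\in(0,1)$ be a number which we shall choose in terms of $t$ only.

\emph{Tiles.} For $\tau\in T(\A)$, the algebra $\pi_\tau(\A)''$ is injective of type $\mathrm{II}_1$, hence hyperfinite \cite{Connes76}. So it contains a unital copy of $E\otimes M_2$, with $E$ finite dimensional, such that each $u\in F$ is as close as we wish in $2$-norm to a contraction $u_E\in E\otimes1$. By the Kaplansky theorem for order zero maps \cite[Lemma 1.1]{HKW}, this inclusion is a pointwise $2$-norm limit of order zero maps $\varphi:E\otimes M_2\to\A$.

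Write $\varphi=\varphi(1)\pi_\varphi$, with $\pi_\varphi$ the supporting homomorphism into $\Ult^{**}$. For each simple summand, with matrix units $e_{ij}$, let $p$ be given by Lemma (\ref{projection-lemma}) for $\varphi(e_{11})-\frac12$, and set $\pi(e_{ij})=\pi_\varphi(e_{i1})p\,\pi_\varphi(e_{1j})$. These elements lie in $\Ult$ since $\varphi(e_{11})p\geq p/2$. They define a homomorphism $\pi$ with $\varphi(y)\pi(1)=\varphi(1)\pi(y)$ and $1-\pi(1)\leq2(1-\varphi(1))$. So $\pi$ is close to $\varphi$ in $2$-norm for every trace at which $1-\varphi(1)$ is small.

By compactness of $T(\A)$, we obtain homomorphisms $\pi_m:E_m\otimes M_2\to\Ult$, for $1\leq m\leq n$, and elements $u_m\in\pi_m(E_m\otimes1)$, for $u\in F$, with the following property. If:
\begin{equation*}
y_m=\sum_{u\in F}\left((u-u_m)^*(u-u_m)+(u-u_m)(u-u_m)^*\right),
\end{equation*}
then each limit trace $\tau$ satisfies, for at least one $m$:
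\begin{equation}\label{good-eq}
\tau(1-\pi_m(1))+\delta^{-2}\tau(y_m)\leq t.
\end{equation}

\emph{Selection.} Let $\mathfrak C_m$ be the commutant of the range of $\pi_m$ in $\pi_m(1)\Ult\pi_m(1)$. It is a finite direct sum of corners of $\Ult$, so Lemma (\ref{projection-lemma}) holds in it. Let $q\in\mathfrak C_m$ be a projection and $y\in\Ult$ be self-adjoint. Average $qyq$ over the unitary group of the range of $\pi_m$, and apply that lemma. We obtain a projection $r\leq q$ in $\mathfrak C_m$ such that, for all traces, $\tau(ry)\geq0$, and $\tau(q'y)\leq0$ for every projection $q'\leq q-r$ in $\mathfrak C_m$.

For $m=1,\ldots,n$ in turn, start from $\pi_m(1)$ and remove three such projections $r_1,r_2,r_3$, using successively:
\begin{equation*}
y=y_m-\delta^2,\qquad y=t-x,\qquad y=\sum_{l<m}q_l-\varepsilon.
\end{equation*}
Let $q_m$ be what remains, and let $S=\sum_mq_m$. For every limit trace $\tau$:
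\begin{equation}\label{tiles-eq}
\tau(q_my_m)\leq\delta^2\tau(q_m),\qquad\tau(xS)\geq t\tau(S),\qquad\sum_{l\neq m}\tau(q_lq_m)\leq2\varepsilon\tau(S).
\end{equation}
In particular $\tau(S)^2\leq\tau(S^2)\leq3\tau(S)$, so $\tau(S)\leq3$. The removed projections satisfy $\tau(r_1)\leq\delta^{-2}\tau(y_m)$, $\tau(r_2x)\leq t$ and $\tau(r_3)\leq\tau(S)/\varepsilon$. Choosing $m$ as in (\ref{good-eq}), we get $\tau(x)\leq2t+(1+1/\varepsilon)\tau(S)$, and so:
\begin{equation}\label{cover-eq}
\tau(S)\geq\tfrac\varepsilon2(\tau(x)-2t).
\end{equation}

\emph{Orthogonalization.} For $z\in M_2$, let $\Theta_m(z)=q_m\pi_m(1\otimes z)$ and $\Theta=\sum_m\Theta_m$. Fix a smooth $f$ with values in $[0,1]$, supported in $(0,2)$, with $f(1)=1$. With $H=\Theta(e_{11}-e_{22})$ and $H'=\Theta(e_{12}+e_{21})$, let:
\begin{equation*}
v=f(H)\left(f(H')-f(-H')\right)f(-H).
\end{equation*}
This is a contraction with $v^2=0$. Fix a limit trace $\tau$, to which all $L^p$-norms now refer. As $\Theta_m(z)$ commutes with $u_m$, the Cauchy-Schwarz inequality and (\ref{tiles-eq}) give $\|[u,\Theta(z)]\|_1\leq2\delta\tau(S)\|z\|\leq6\delta\|z\|$. Since $\|[u,e^{isH}]\|_1\leq|s|\,\|[u,H]\|_1$, and likewise for $H'$, Fourier inversion gives $\|[u,v]\|_2^2\leq2\|[u,v]\|_1\leq C_1\delta$.

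To prove (\ref{tiling-eq}), view $\pi_\tau(\Ult)''$ as the first corner of the finite von Neumann algebra $M_n(\pi_\tau(\Ult)'')$. Let $W$ have first row $(q_1,\ldots,q_n)$ and other rows zero. Let $\Delta(z)=\operatorname{diag}(\Theta_m(z))$, $D=\Delta(1)$ and $G=W^*W=DGD$. Then $\|D\|_2^2=\tau(S)$ and $\|G-D\|_2^2\leq2\varepsilon\tau(S)$. Write $W=UG^{1/2}$ with $U$ unitary, so $\Theta(z)=UG^{1/2}\Delta(z)G^{1/2}U^*$. Both $|\sqrt s-1|$ and its square are at most $|s-1|$. Hence the homomorphism $\Psi=U\Delta(\cdot)U^*$ satisfies:
\begin{equation*}
\|\Theta(z)-\Psi(z)\|_2\leq3\|z\|\sqrt{2\varepsilon\tau(S)}\quad\text{and}\quad\|S-\Psi(1)\|_1\leq\sqrt{2\varepsilon}\,\tau(S).
\end{equation*}
The formula defining $v$, applied to $\Psi$, returns $\Psi(e_{12})$. Lipschitz functions are Lipschitz for the $2$-norm on self-adjoint operators. Therefore, with universal constants $C_2,C_3\geq1$, we have $\|v-\Psi(e_{12})\|_2\leq C_2\sqrt{\varepsilon\tau(S)}$, and then $\|v^*v+vv^*-S\|_1\leq C_3\sqrt\varepsilon\,\tau(S)$. Take $\sqrt\varepsilon=t/(2C_3)$. By (\ref{tiles-eq}) and (\ref{cover-eq}), we obtain (\ref{tiling-eq}) with $c=t\varepsilon/4$.
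\end{proof}

We use the following theorem of Kirchberg and R{\o}rdam, which builds on \cite{MS}. In its statement, we use that quasitraces on nuclear algebras are traces \cite{Haagerup}.

\begin{theorem}[{\cite[Section 5]{KR}}]\label{KR-thm}
Let $\A$ be separable, simple, unital, nuclear, stably finite and infinite dimensional. Assume that $M_2$ embeds unitally in $\Ult\cap\A'$. Assume also that there is $\eta'>0$ such that $\sup_\tau d_\tau(a)<\eta'\inf_\tau d_\tau(b)$ implies $a\precsim b$, for all positive $a,b\in\A$. Then $\A\cong\A\otimes\JS$.
\end{theorem}

\begin{proof}[Proof of Theorem (\ref{main-thm})]
Hypothesis (\ref{comp-hyp}) holds by Proposition (\ref{hyp-prop}), Corollary (\ref{trace-cor}) and Theorem (\ref{comparison-thm}). So Assertion (1) follows from Proposition (\ref{sr-prop}).

We turn to Assertion (2). Let $\Sigma\subseteq\Ult$ be a separable C*-subalgebra, let $\varphi:M_2\to\Ult\cap\Sigma'$ be an order zero map, and let $x=1-\varphi(1)$. Apply Lemma (\ref{tiling-lemma}) to the algebra generated by $\Sigma$ and $\varphi(M_2)$. The element $v$ gives an order zero map $\psi$ on $M_2$ with $\psi(1)=v^*v+vv^*$. The order zero maps $\varphi$ and $x\psi$ have commuting ranges, and $\varphi(1)+x\psi(1)\leq1$. By \cite[Lemma 7.6]{KR}, this sum is $\varphi'(1)$ for an order zero map $\varphi':M_2\to\Ult\cap\Sigma'$. For every limit trace:
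\begin{equation*}
\tau(1-\varphi'(1))\leq(1-c)\,\tau(1-\varphi(1))+2ct.
\end{equation*}
Iterating from $\varphi=0$, we reach $\tau(1-\varphi(1))\leq3t$ for all limit traces. As $t$ is arbitrary, a diagonal argument gives a unital order zero map, that is, a unital embedding of $M_2$ in $\Ult\cap\Sigma'$. Repeating this, we embed $M_k$ unitally in $\Ult\cap\A'$, where $k\geq K$ is a power of $2$. Let $e_{ij}$ be its matrix units.

Let $b\in\A$ be a nonzero positive contraction and $\beta=\inf_\tau d_\tau(b)>0$. By compactness, some $b'=b^{1/n}$ satisfies $\tau(b')>\beta/2$ for all $\tau$. The elements $b'e_{ii}$ are orthogonal positive contractions in the image of $\ell^\infty(\her(b))$, and each has trace at least $\beta/(2k)$. We lift them to orthogonal positive contractions and choose a coordinate. This gives orthogonal $b_1,\ldots,b_K\in\her(b)$ with $d_\tau(b_i)\geq\beta/(4k)$ for all $\tau\in T(\A)$. If $\sup_\tau d_\tau(a)<\eta\beta/(4k)$, then $a\precsim\bigoplus_ib_i\precsim b$. So Theorem (\ref{KR-thm}) applies.

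Last, we prove Assertion (3). Let $a,b\in M_r(\A)$ be positive with $d_\tau(a)<d_\tau(b)$, and let $\varepsilon>0$. By Glimm's lemma, $\her(b)$ contains nonzero positive contractions $c,c'$ with $c'c=c$ and $d_\tau(c')<d_\tau(b)-d_\tau(a)$. Then $b'=(1-c')b(1-c')$ is orthogonal to $c$, and $d_\tau(b')>d_\tau(a)$. By Glimm's lemma and simplicity, there is a nonzero positive $c_0\in\A$ with $c_0\otimes1_{Kr}\precsim c$.

In the factor $M_r(\pi_\tau(\A)'')$, the support of $a$ is subequivalent to that of $b'$. By Kaplansky's theorem, there is a contraction $x\in\overline{b'M_r(\A)}$ such that $y=a^{1/2}(1-x^*x)a^{1/2}$ has trace as small as we wish. We have $y\leq y_0\otimes1_r$, where $y_0=r\sum_iy_{ii}$. So we may assume that $d_\tau((y_0-\varepsilon)_+)\leq\tau(y_0)/\varepsilon\leq\eta d_\tau(c_0)$. Since $a\leq a^{1/2}x^*xa^{1/2}+(y_0-\varepsilon)_+\otimes1_r+\varepsilon$, Theorem (\ref{comparison-thm}) gives:
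\begin{equation*}
(a-\varepsilon)_+\precsim b'\oplus(c_0\otimes1_{Kr})\precsim b'\oplus c\precsim b.
\end{equation*}
As $\varepsilon$ is arbitrary, $a\precsim b$.
\end{proof}

\section{Applications to polynomial growth, rapid decay and solenoids}

We begin with consequences whose statements involve no metric. A \emph{filtration} of $\A$ is an increasing sequence of finite dimensional self-adjoint subspaces $V_n$, with dense union, such that $V_0=\C1$ and $V_mV_n\subseteq V_{m+n}$. Given $D>0$, we set:
\begin{equation}\label{filtration-eq}
\Lip(x)=\sup_{n\in\N}\,(1+n)^{D+1}\dist(x,V_n).
\end{equation}
Approximating $xy$ by the product of best approximations of $x$ and $y$ in $V_{\lfloor n/2\rfloor}$ shows that $(\A,\Lip)$ is a Lipschitz algebra of constant $2^{D+2}$.

We say that $\A$ has \emph{polynomial growth} when it has a dense unital *-subalgebra of finite Gelfand-Kirillov dimension. This means that there is $D_0$ such that $\dim V^n=O(n^{D_0})$ for every finite dimensional subspace $V$ of this subalgebra.

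\begin{corollary}\label{growth-cor}
A separable, simple, unital, infinite dimensional C*-algebra of polynomial growth is nuclear, stably finite and $\JS$-stable, and has nuclear dimension at most one. If it satisfies the universal coefficient theorem, then it is classified by its Elliott invariant, and it is an inductive limit of subhomogeneous C*-algebras.
\end{corollary}

\begin{proof}
Choose a sequence of self-adjoint elements of the dense subalgebra which generates $\A$. Assign positive integer weights to them, and let $V_n$ be spanned by the words of total weight at most $n$. If the weights increase fast enough, then $\dim V_n\leq(1+n)^D$, with $D=D_0+1$. So $\A$ is nuclear by \cite{KV}. There is a linear projection $T$ onto $V_n$ of norm at most $\dim V_n$. With $\Lip$ as in (\ref{filtration-eq}), we have $\|x-Tx\|\leq2\Lip(x)/(1+n)$. Thus the metric dimension is at most $2D$, and Theorem (\ref{main-thm}) applies. The remaining statements follow from \cite{CETWW} and from the classification theorem \cite[Section 6]{TWW}.
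\end{proof}

A countable group $G$ has \emph{rapid decay} \cite{Jolissaint} when there are a proper length function and constants $C,D$ such that $\|\lambda(f)\|\leq C(1+n)^D\|f\|_{\ell^2}$ for every $f$ supported in the ball of radius $n$.

\begin{corollary}\label{RD-cor}
Let $G$ be a countably infinite group with rapid decay, and let $\sigma$ be a multiplier of $G$. If $C_r^*(G,\sigma)$ is simple, then it has stable rank one. If moreover its trace is unique, then it has strict comparison. In particular, if $C_r^*(G)$ is simple, then it has stable rank one and strict comparison.
\end{corollary}

\begin{proof}
For $n\geq1$, let $V_n$ be spanned by the ball of radius $n$. Let $\tau$ be the canonical trace. Since $\|\lambda_\sigma(f)\|\leq\|\lambda(|f|)\|$, rapid decay holds in the twisted algebra. Applying it to a best approximation of $x$ in $V_n$ gives, with $\Lip$ as in (\ref{filtration-eq}):
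\begin{equation*}
\|x\|\leq\frac{1+C}{1+n}\Lip(x)+C(1+n)^D\|x\|_{2,\tau}.
\end{equation*}
This is a tracial Sobolev inequality, so Theorem (\ref{main-thm}) applies. If $C_r^*(G)$ is simple, then its trace is unique by \cite{BKKO}.
\end{proof}

We conclude with the quantum metrics defined by ergodic actions, which are the setting of \cite{LP}.

\begin{corollary}\label{ergodic-cor}
Let $G$ be a compact group with a continuous length function $\ell$ for which it has finite upper box dimension. If $G$ has a strongly continuous ergodic action $\alpha$ on a simple, unital, infinite dimensional C*-algebra $\A$, then $\A$ is $\JS$-stable.
\end{corollary}

\begin{proof}
The algebra $\A$ is separable and nuclear, and its invariant state $\tau$ is a trace \cite{HLS,DLRZ}. Let $\Lip(x)=\sup_{g\neq1}\|x-\alpha^g(x)\|/\ell(g)$, as in \cite{Rieffel98}. Let $x_\delta$ be the average of $\alpha^g(x)$ over the ball $B_\delta$ of radius $\delta$, for the Haar probability measure $\mu$. Then $\|x-x_\delta\|\leq\delta\Lip(x)$, while:
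\begin{equation*}
x_\delta^*x_\delta\leq\frac1{\mu(B_\delta)}\int_G\alpha^g(x^*x)\,d\mu(g)=\frac{\tau(x^*x)}{\mu(B_\delta)}.
\end{equation*}
The number $1/\mu(B_\delta)$ is at most the number of balls of radius $\delta$ needed to cover $G$. We thus have a tracial Sobolev inequality.
\end{proof}

The square of the solenoid group has finite upper box dimension for the length function $(g_n)_{n\in\N}\mapsto\sup_n2^{-n}\ell_0(g_n)$, where $\ell_0$ is the flat length on the $2$-torus. Corollary (\ref{ergodic-cor}) therefore recovers the known $\JS$-stability of the simple noncommutative solenoids from a metric estimate, without using their description as limits of quantum tori.

\end{document}
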